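\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Matrix coefficients and multipliers]{Matrix coefficients and Herz--Schur multipliers in higher rank}
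\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a simple Lie group of real rank one, the spherical functions are Herz--Schur multipliers throughout the open strip in which they are bounded. In higher rank this fails. We find the domain that replaces the strip for $\SL(n,\R)$ and $\SL(n,\C)$: the Helgason--Johnson bounds must be halved and rounded up. The description is exact away from the boundary and the reducible parameters. It comes from a multiplier theorem with the optimal exponential rate of decay at infinity, which applies to all smooth matrix coefficients. On an arbitrary semisimple group, we show that a spherical function is a multiplier whenever it lies in $L^p$ for some $p<4$, and on split and complex groups we prove a necessary condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact group. A continuous function $f$ on $G$ is a \emph{Herz--Schur multiplier}, or simply a multiplier, if there are bounded Hilbert space valued functions $b$ and $b'$ on $G$ such that
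\[
f(x^{-1}y)=\langle b(y),b'(x)\rangle\qquad\forall x,y\in G.
\]
The infimum of $\sup\|b\|\sup\|b'\|$ is written $\|f\|_{\cb}$. These functions are the completely bounded multipliers of the Fourier algebra $A(G)$ \cite{BF84}. The basic examples are the matrix coefficients of unitary, or uniformly bounded, representations.

Our main concern is the group $G\coloneqq\SL(n,\F)$, where $\F$ is $\R$ or $\C$; put $d\coloneqq\dim_\R\F$. Its spherical functions $\phi_\lambda$ are matrix coefficients of the principal series representations $\pi_\lambda$, where $\lambda\in\C^n$ and $\lambda_1+\dots+\lambda_n=0$. By the theorem of Helgason and Johnson \cite{HJ}, $\phi_\lambda$ is bounded if and only if
\begin{equation}\label{eq:HJ}
\sum_{i\in I}\Re\lambda_i\le \frac d2\, j(n-j)
\end{equation}
whenever $0<j<n$ and $I$ is a $j$-element subset of $\{1,\dots,n\}$. We shall prove that $\phi_\lambda$ is a multiplier if
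\begin{equation}\label{eq:main}
\sum_{i\in I}\Re\lambda_i<\frac d2\Bigl\lceil\frac{j(n-j)}{2}\Bigr\rceil
\end{equation}
for all such $j$ and $I$. Conversely, if $\pi_\lambda$ is irreducible and $\phi_\lambda$ is a multiplier, then \eqref{eq:main} holds with $\le$ in place of $<$. Hence \eqref{eq:main} describes exactly the interior of the set of parameters for which $\phi_\lambda$ is a multiplier.

The subject begins with Kunze and Stein \cite{KS60}, who continued the principal series of $\SL(2,\R)$ analytically to a strip of uniformly bounded representations. Cowling \cite{C83} did the same for all simple groups of real rank one. De Canni\`ere and Haagerup \cite{DCH} and Cowling and Haagerup \cite{CH} studied the spherical functions of these groups as multipliers, and deduced that the groups are weakly amenable. Precise multiplier norms were found by Steenstrup \cite{St}, and were estimated for other $K$-types of $\SL(2,\R)$ by Astengo, Cowling and Di Blasio \cite{ACD}.

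The model for much of this is Haagerup's paper on free groups \cite{H79}, which contains both a convolution inequality and a construction of multipliers. The inequality led Bruno, Cowling, Nicola and Tabacco \cite{BCNT} to mean square estimates for all matrix coefficients of the irreducible unitary representations of $\SL(2,\R)$. They asked for an extension to other semisimple groups, and Cowling \cite{C23} provided one. Here we take up the multiplier side of the theory in higher rank.

In higher rank there are obstructions. They were found by Haagerup \cite{H16} and, in quantitative form, by Lafforgue \cite{L}, Lafforgue and de la Salle \cite{LdlS}, and Haagerup and de Laat \cite{HdL}. These obstructions come from $\SL(3)$ and $\Sp(2)$. For $n=3$, Lafforgue's estimate already has the strength of \eqref{eq:main}. In the positive direction, Kunze and Stein \cite{KS61} constructed uniformly bounded representations of $\SL(n,\C)$ on a tube whose width does not grow with $n$. There are also multiplier theorems of H\"ormander--Mikhlin type, due to Parcet, Ricard and de la Salle \cite{PRS}, to Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT}, and to Caspers \cite{Cas}. At the endpoint $p=\infty$ that we consider, their methods require decay at infinity of essentially square integrable type. To our knowledge, the correct rate of decay has not been determined when $n\ge4$.

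Our purpose is to find this rate. We show that, on every semisimple group, about half the decay needed for square integrability is enough. For $\SL(n,\F)$ this is optimal when $n$ is odd. When $n$ is even it can be improved by an explicit amount, and is then optimal. The sufficient conditions apply to all smooth functions whose left and right derivatives decay, and so to all smooth matrix coefficients. Our necessary condition holds for all split and complex simple groups. Outside the special linear groups we do not in general obtain matching conditions, and we do not decide what happens on the boundary of \eqref{eq:main}.

Several ingredients come from earlier work. Passing to the subgroup $NA$ is the method of \cite{CH}. The proof of Theorem \ref{thm:general} is a smooth version of the splitting of a matrix into a row part and a column part \cite{V,BF91}. Fourier multipliers that are powers of the determinant go back to Stein \cite{S67}. Fourier analysis on a Heisenberg subgroup is the source of the obstruction in \cite{H16}; we use the whole of $N$ instead.

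The paper is arranged as follows. Section 2 gives the sufficient condition for all semisimple groups, and Section 3 improves it for $\SL(2k,\F)$. Section 4 gives the necessary condition. In Section 5 we combine these results, and add an application to Fourier multipliers on noncommutative $L^p$ spaces.

The notation $x\lesssim y$ means that $x/y$ is bounded above, uniformly in the variables under discussion. The letter $c$ denotes an exponent that depends only on $G$ and may change from line to line.

\section{General semisimple groups}

In this section, $G$ is a noncompact connected semisimple Lie group with finite centre. Fix an Iwasawa decomposition $G=NAK$. Let $M$ be the centraliser of $A$ in $K$, let $W$ be the Weyl group, with longest element $w_0$, and let $\fa^+$ be the closed positive chamber. As usual, $\rho$ is half the sum of the positive roots, counted with multiplicity. Define $H(g)\in\fa^+$ and $Y(g)\in\fa$ by $g\in K\exp(H(g))K$ and $g\in N\exp(Y(g))K$. Then
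\begin{equation}\label{eq:lip}
|H(xgy)-H(g)|\le|H(x)|+|H(y)|\qquad\text{and}\qquad |Y(g)|\le|H(g)|.
\end{equation}
For $\xi,\eta\in\fa^*$, we write $\xi\prec\eta$ if $\xi(H)<\eta(H)$ for all $H\in\fa^+\setminus\{0\}$.

For $\lambda\in\fa^*_\C$, the representation $\pi_\lambda$ acts by right translations on the functions $v$ on $G$ such that $v(manx)=e^{(\lambda+\rho)(\log a)}v(x)$. Integration over $K$ pairs it with $\pi_{-\lambda}$, and
\[
\phi_\lambda(g)\coloneqq\int_K e^{(\lambda+\rho)(Y(kg))}\dd k .
\]
Since $\phi_{w\lambda}=\phi_\lambda$, we may suppose that $\xi\coloneqq\Re\lambda$ is dominant. With supremum norms taken over $K$, we then have
\begin{equation}\label{eq:coef}
\begin{gathered}
|\langle\pi_\lambda(g)v,\tilde v\rangle|\le\|v\|_\infty\|\tilde v\|_\infty\,\phi_\xi(g),\\
\phi_\xi(\exp H)\lesssim(1+|H|)^c e^{(\xi-\rho)(H)}\qquad\forall H\in\fa^+ .
\end{gathered}
\end{equation}
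See \cite{GV,Kn} for these standard facts.

Let $\cU$ be the complexified enveloping algebra of $G$. We use Harish-Chandra's notation $f(u;g;u')$ for the derivative of $f$ at $g$ by $u\in\cU$ on the left and $u'\in\cU$ on the right. Thus
\begin{equation}\label{eq:move}
f(g;u_1u_2)=f(\Ad(g)u_1;g;u_2).
\end{equation}
A smooth function $f$ is a \emph{symbol of exponent} $\xi\in\fa^*$ if
\[
|f(u;g;u')|\le C_{u,u'}\,e^{(\xi-\rho)(H(g))}\qquad\forall g\in G\quad\forall u,u'\in\cU .
\]
By \eqref{eq:coef}, if $\Re\lambda$ is dominant and $\Re\lambda\prec\xi$, then every matrix coefficient of $\pi_\lambda$ between smooth vectors is a symbol of exponent $\xi$.

A smooth function $f$ is a \emph{bump at} $H\in\fa^+$ if it is supported in the shell $\{g:|H(g)-H|\le R\}$ and $|f(u;g;u')|\le C_{u,u'}$ everywhere. In estimates for bumps, the implied constants may depend on $R$ and the $C_{u,u'}$, but not otherwise on $f$ or $H$. Derivatives of bumps at $H$ are bumps at $H$, and so are their left and right translates by elements of a compact set. Further, $\check f(g)\coloneqq f(g^{-1})$ defines a bump at $-w_0H$.

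\begin{theorem}\label{thm:general}
For all $H\in\fa^+$ and all bumps $f$ at $H$,
\[
\|f\|_{\cb}\lesssim(1+|H|)^c e^{\rho(H)/2}.
\]
Every symbol of exponent $\xi$, where $\xi\prec\frac12\rho$, is a multiplier.
\end{theorem}

The proof rests on two lemmas. For $a\in A$, define $f_a$ on $N$ by $f_a(n)\coloneqq f(na)$.

\begin{lemma}\label{lem:reduce}
Let $\mu$ be a positive function on $\fa^+$. Suppose that $\|f_a\|_{A(N)}\lesssim\mu(H)$ for all $a\in A$, all $H\in\fa^+$ and all bumps $f$ at $H$. Then $\|f\|_{\cb}\lesssim(1+|H|)^{\dim A}\mu(H)$ for all bumps $f$ at $H$.
\end{lemma}

\begin{lemma}\label{lem:measure}
If $f$ is a bump at $H$ and $a=\exp Y$, then the measure of the support of $f_a$ is $\lesssim(1+|H|)^c e^{\rho(H)+\rho(Y)}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix a large integer $m$. By cutting off a parametrix for a high power of an invariant elliptic operator on $N$, we may write the Dirac measure as a finite sum $\sum_i\chi_i*u_i$. Here $\chi_i\in C^m_c(N)$, and $u_i$ is a distribution supported at the identity. Hence
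\begin{equation}\label{eq:param}
f_a=\sum_i\chi_i*(f^i)_a ,
\end{equation}
where each $f^i$ is a left derivative of $f$, and so is a bump at $H$. Since $\|\chi*F\|_{A(N)}\le\|\chi\|_2\|F\|_2$, Lemma \ref{lem:measure} gives
\begin{equation}\label{eq:onesided}
\|f_a\|_{A(N)}\lesssim(1+|H|)^c e^{(\rho(H)+\rho(Y))/2}.
\end{equation}
The norm of $A(N)$ is preserved by inversion and by automorphisms of $N$, and $f_a(n^{-1})=\check f_{a^{-1}}(a^{-1}na)$. Therefore
\begin{equation}\label{eq:flip}
\|f_a\|_{A(N)}=\|\check f_{a^{-1}}\|_{A(N)}.
\end{equation}
As $\rho(-w_0H)=\rho(H)$, it follows that \eqref{eq:onesided} also holds with $-Y$ in place of $Y$. We take the geometric mean of the two estimates and apply Lemma \ref{lem:reduce} to obtain the first assertion.

Partition $\fa^+$ into Borel sets $E_i$ of bounded diameter, choose $H_i\in E_i$, and arrange that the number of $H_i$ in a ball grows polynomially with the radius. Take $\chi\in C_c^\infty(G)$ with integral $1$, and let $\eta_i$ be the indicator function of $\{g:H(g)\in E_i\}$ convolved on both sides with $\chi$. Then $\eta_i$ is a bump at $H_i$ and $\sum_i\eta_i=1$. If $f$ is a symbol of exponent $\xi$, then $e^{(\rho-\xi)(H_i)}f\eta_i$ is a bump at $H_i$. So
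\[
\sum_i\|f\eta_i\|_{\cb}\lesssim\sum_i(1+|H_i|)^c e^{(\xi-\rho/2)(H_i)},
\]
which is finite when $\xi\prec\frac12\rho$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reduce}]
Choose a lattice $\Gamma$ in $A$ and a relatively compact fundamental domain $A_0$ for it, and put $\Omega\coloneqq A_0K$. Each element of $G$ is uniquely of the form $pn\omega$, where $p\in\Gamma$, $n\in N$ and $\omega\in\Omega$. If $x=pn\omega$, $y=p'n'\omega'$ and $a\coloneqq p^{-1}p'$, then
\[
x^{-1}y=\omega^{-1}n^{-1}n''a\,\omega',\qquad\text{where}\quad n''\coloneqq an'a^{-1}.
\]
Split the kernel $f(x^{-1}y)$ according to the value of $a\in\Gamma$. By \eqref{eq:lip}, the number of nonzero pieces is $\lesssim(1+|H|)^{\dim A}$. Each piece is a direct sum of copies of the kernel
\[
\bigl((n,\omega),(n'',\omega')\bigr)\mapsto f(\omega^{-1}n^{-1}n''a\,\omega'),
\]
so it is enough to bound the Schur multiplier norm of this kernel.

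The map that sends $(\omega,\omega')\in G\times G$ to the function $n\mapsto f(\omega^{-1}na\,\omega')$ is smooth, with values in $A(N)$. By hypothesis, each of its derivatives has norm $\lesssim\mu(H)$ on compact sets. Using a partition of unity and Fourier series in local coordinates, we may write it on $\Omega\times\Omega$ as $\sum_je_j(\omega)e_j'(\omega')F_j$, where $|e_j|\le1$, $|e_j'|\le1$ and $\sum_j\|F_j\|_{A(N)}\lesssim\mu(H)$. Finally, the kernel $F_j(n^{-1}n'')$ has Schur multiplier norm at most $\|F_j\|_{A(N)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:measure}]
Let $S$ be the shell $\{g:|H(g)-H|\le R+1\}$. Its Haar measure is $\lesssim e^{2\rho(H)}$. In Iwasawa coordinates, Haar measure is $e^{-2\rho(\log a)}\dd n\dd a\dd k$. Since $S$ is bi-$K$-invariant, \eqref{eq:coef} gives
\begin{align*}
\int_{\fa}e^{-\rho(Y')}\bigl|\{n:n\exp Y'\in S\}\bigr|\dd Y'
&=\int_Se^{\rho(Y(g))}\dd g\\
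&=\int_S\phi_0(g)\dd g\lesssim(1+|H|)^ce^{\rho(H)}.
\end{align*}
By \eqref{eq:lip}, the set in the first integrand contains the support of $f_a$ whenever $|Y'-Y|\le1$. The lemma follows.
\end{proof}

\section{The special linear groups}

Now let $G\coloneqq\SL(n,\F)$, with $A$ diagonal and $N$ upper triangular. The simple roots are $\alpha_j(H)\coloneqq H_j-H_{j+1}$, and every root has multiplicity $d$. Denote the fundamental coweights by $\omega_j$. Then $\xi(\omega_j)=\xi_1+\dots+\xi_j$ for all $\xi\in\fa^*$, and $\rho(\omega_j)=\frac d2j(n-j)$. When $n$ is even, put $\theta\coloneqq\alpha_1+\alpha_3+\dots+\alpha_{n-1}$. Define
\[
\lambda_0\coloneqq
\begin{cases}
\frac12\rho&\text{if $n$ is odd},\\[2pt]
\frac12\rho+\frac d4\theta&\text{if $n$ is even}.
\end{cases}
\]
Then $\lambda_0$ is dominant. Moreover, $j(n-j)$ is odd exactly when $n$ is even and $j$ is odd, so
\begin{equation}\label{eq:lambda0}
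\lambda_0(\omega_j)=\frac d2\Bigl\lceil\frac{j(n-j)}2\Bigr\rceil .
\end{equation}

\begin{theorem}\label{thm:SL}
For all $\varepsilon>0$, all $H\in\fa^+$ and all bumps $f$ at $H$,
\[
\|f\|_{\cb}\lesssim_\varepsilon e^{(\rho-\lambda_0)(H)+\varepsilon|H|}.
\]
Every symbol of exponent $\xi$, where $\xi\prec\lambda_0$, is a multiplier.
\end{theorem}

For odd $n$ this follows from Theorem \ref{thm:general}, so for the rest of the section $n=2k$. Let $\cU_0$ be $\cU$ if $\F=\R$, and the subalgebra of holomorphic differential operators if $\F=\C$. In both cases, $\cU_0$ is the enveloping algebra of $\mathfrak{sl}(n,\C)$. Consider the abelian normal subgroup
\[
V\coloneqq\Bigl\{\begin{pmatrix}1&X\\0&1\end{pmatrix}:X\in M_k(\F)\Bigr\}
\]
of $N$, and let $P\in\cU_0$ be the operator $\det(\partial/\partial X_{ij})$. It is fixed by $\Ad(N)$ and has weight $2\varpi$, where $\varpi(H)\coloneqq H_1+\dots+H_k$.

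Let $E\coloneqq\Lambda^k\C^n$, with its usual orthonormal basis of vectors $e_I$, where $I$ runs over the $k$-element subsets of $\{1,\dots,n\}$. Write $e$ for $e_{\{1,\dots,k\}}$, the vector of highest weight $\varpi$. The improvement on Theorem \ref{thm:general} comes from the fact that applying $P$ produces extra decay.

\begin{lemma}\label{lem:det}
If all the derivatives $f(u;\,\cdot\,;u')$ of $f$ are bounded, then
\[
|f(g;P)|\lesssim\|ge\|\,e^{-\theta(H(g))/2}\qquad\forall g\in G .
\]
The implied constant depends only on the bounds for the derivatives.
\end{lemma}

We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem \ref{thm:SL}]
Fourier transformation on the cosets of $V$ turns $P$ into multiplication by a constant multiple of $\det\zeta$, where $\zeta\in M_k(\F)$. This polynomial is invariant under the action of $N$. Hence bounded functions of $P$ commute with both left and right translations on $L^2(N)$.

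Fix $s\in(0,d/2)$. The function $|\det\zeta|^{-2s}$ is homogeneous, and it is locally integrable on $M_k(\F)$. So $|P|^{-s}\chi_i\in L^2(N)$ for the functions $\chi_i$ of \eqref{eq:param}, provided that $m$ is large enough. For $F\in C_c^\infty(N)$, we have
\[
\chi_i*F=(|P|^{-s}\chi_i)*(|P|^sF);
\]
this follows by cutting off to the spectral set where $\delta<|P|<1/\delta$ and letting $\delta\to0$. Since $s<1$, H\"older's inequality on the Fourier transform side gives
\begin{equation}\label{eq:holder}
\|\chi_i*F\|_{A(N)}\lesssim\bigl\||P|^sF\bigr\|_2\lesssim\|PF\|_2^s\,\|F\|_2^{1-s}.
\end{equation}

Let $f$ be a bump at $H$, let $a=\exp Y$, and take $F\coloneqq(f^i)_a$, as in \eqref{eq:param}. Because $\|nae\|=e^{\varpi(Y)}$, Lemma \ref{lem:det} shows that
\[
|PF(n)|=e^{-2\varpi(Y)}|f^i(na;P)|\lesssim e^{-\varpi(Y)-\theta(H)/2}.
\]
By \eqref{eq:param}, \eqref{eq:holder} and Lemma \ref{lem:measure},
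\[
\|f_a\|_{A(N)}\lesssim(1+|H|)^c\exp\Bigl(\tfrac12\rho(H)-\tfrac s2\theta(H)+\tfrac12\rho(Y)-s\varpi(Y)\Bigr).
\]
Both $\rho$ and $\theta$ are fixed by $-w_0$, so by \eqref{eq:flip} the same estimate holds with $-Y$ in place of $Y$. Taking the geometric mean and applying Lemma \ref{lem:reduce}, we find that
\[
\|f\|_{\cb}\lesssim(1+|H|)^c\exp\bigl(\tfrac12\rho(H)-\tfrac s2\theta(H)\bigr).
\]
The first assertion follows on taking $s$ close to $d/2$. The second follows from the first as in the proof of Theorem \ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:det}]
Write $g=k_1bk_2$, where $k_1,k_2\in K$, $b=\exp H$ and $H=H(g)$. Put $f'(x)\coloneqq f(k_1xk_2)$. Then $f'$ has bounded derivatives, uniformly in $k_1$ and $k_2$, and $f(g;P)=f'(b;\Ad(k_2)P)$.

We claim that if $u\in\cU_0$ is a fixed element of weight $\sum_jq_j\alpha_j$, then
\begin{equation}\label{eq:weight}
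|f'(b;u)|\lesssim\exp\Bigl(\sum_j\min(q_j,0)\,\alpha_j(H)\Bigr).
\end{equation}
By the Poincar\'e--Birkhoff--Witt theorem, we may suppose that $u=u_1u_2$, where $u_1$ is a product of negative root vectors and $u_2$ is a product of Cartan elements and positive root vectors. If the weight of $u_1$ is $\sum_jq_j'\alpha_j$, then $q_j'\le\min(q_j,0)$ for all $j$. Now \eqref{eq:move} shows that $f'(b;u)=\exp(\sum_jq_j'\alpha_j(H))f'(u_1;b;u_2)$, and the claim follows.

As $P$ is a highest weight vector of weight $2\varpi$, there is an equivariant linear map $\iota\colon E\otimes E\to\cU_0$ such that $\iota(e\otimes e)=P$. Put $z\coloneqq k_2e=\sum_Iz_Ie_I$. Then $\|z\|=1$, $\|bz\|=\|ge\|$, and
\[
\Ad(k_2)P=\sum_{I,J}z_Iz_J\,\iota(e_I\otimes e_J).
\]
The weight of $e_I$ is $\sum_jr_j(I)\alpha_j$, where
\[
r_j(I)\coloneqq\#\bigl(I\cap\{1,\dots,j\}\bigr)-\frac j2 .
\]
Note that $|r_j(I)|\ge\frac12$ when $j$ is odd.

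The vector $z$ is decomposable, so its coordinates obey the straightening law \cite[Sections 8.1 and 9.1]{F}. This says that $z_Iz_J$ is a linear combination, with coefficients independent of $z$, of products $z_{I'}z_{J'}$ such that, for all $j$,
\[
r_j(I')\le r_j(J')\qquad\text{and}\qquad r_j(I')+r_j(J')=r_j(I)+r_j(J).
\]
For such a product, $|z_{I'}|\le1$ and $|z_{J'}|\le\|bz\|\exp(-\sum_jr_j(J')\alpha_j(H))$. Combining these bounds with \eqref{eq:weight}, we obtain
\[
\bigl|z_{I'}z_{J'}\,f'(b;\iota(e_I\otimes e_J))\bigr|
\lesssim\|bz\|\exp\Bigl(-\sum_j\max\bigl(r_j(J'),-r_j(I')\bigr)\alpha_j(H)\Bigr).
\]
The maximum is at least $|r_j(J')|$, because $r_j(I')\le r_j(J')$. So the sum in the exponent is at least $\frac12\theta(H)$, as required.
\end{proof}

\section{From multipliers to decay estimates}

In this section, $G$ is the group of $\F$-points of a simply connected simple algebraic group that is split over $\F$. Each root has multiplicity $d$. We define $\cU_0$ as before, and choose root vectors $X_\alpha\in\cU_0$.

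We need the Plancherel formula for $N$. Let $\beta_1,\dots,\beta_l$ be Kostant's cascade of orthogonal positive roots. They span the $(-1)$-eigenspace of $w_0$, and $\sum_{\alpha>0}\alpha=\sum_rn_r\beta_r$ for certain positive integers $n_r$. For $t\in(\F^\times)^l$, let $\tau_t$ be the irreducible unitary representation of $N$ attached by the orbit method to the functional on $\fn$ that sends the element with root coordinates $x_\alpha$ to $\Re\sum_rt_rx_{\beta_r}$. The following facts are known; see \cite{J,Ko12,Wo}.
\begin{itemize}
\item[(a)] The Plancherel measure of $N$ is carried by the $\tau_t$. It is a constant multiple of $\prod_r|t_r|^{dn_r}\dd^\times t$, where $\mathrm{d}^\times t$ is Haar measure on $(\F^\times)^l$.
\item[(b)] There is an $\Ad(N)$-invariant homogeneous polynomial $\Delta$ in the $X_\alpha$, where $\alpha>0$, that has weight $2\rho/d$ and reduces to $\prod_rX_{\beta_r}^{n_r}$ when all the other $X_\alpha$ are set equal to $0$. Its symmetrisation $D$ is central in the enveloping algebra of $\fn$, and acts in $\tau_t$ as a fixed nonzero multiple of $\prod_rt_r^{n_r}$.
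\end{itemize}
For $\SL(n,\F)$, we have $\beta_r(H)=H_r-H_{n+1-r}$ and $n_r=n+1-2r$, where $r\le n/2$, and $\Delta$ is a product of powers of upper right corner minors. For $\Sp(n,\F)$, the roots $H\mapsto H_i+H_j$ index a symmetric $n\times n$ matrix of root vectors, and $\Delta$ is the product of its leading principal minors.

For $h\in\fa$, define the \emph{cost} of a monomial $X_{\gamma_1}\cdots X_{\gamma_p}$ to be $|\gamma_1(h)|+\dots+|\gamma_p(h)|$. Let $\kappa(h)$ be the least cost of a monomial that occurs in $\Delta$. By (b),
\begin{equation}\label{eq:cascade}
\kappa(h)\le\sum_rn_r|\beta_r(h)|.
\end{equation}

\begin{theorem}\label{thm:necessary}
Suppose that $\xi\coloneqq\Re\lambda$ is dominant, that $\pi_\lambda$ is irreducible, and that $\phi_\lambda$ is a multiplier. Then
\[
\xi(H)\le\tfrac12\rho(H)+\tfrac d4\kappa(wH)
\]
for all $w\in W$ and all $H\in\fa^+$ that are annihilated by every simple root orthogonal to $\xi$.
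\end{theorem}

Before the proof we fix some notation. Given $h\in\fa$, expand $D$ in a Poincar\'e--Birkhoff--Witt basis, as a linear combination of monomials $X^-X^0X^+$. Here $X^-$, $X^0$ and $X^+$ are products of root vectors whose roots are respectively negative, zero and positive on $h$. Let $\epsilon(X^+)$ be the value at $h$ of the weight of $X^+$, and let $\sigma(h)$ be the least value of $\epsilon(X^+)$ among the monomials that occur. Every monomial has weight $2\rho/d$, so $\epsilon(X^+)$ is half the cost of the monomial plus $\rho(h)/d$. The monomials of $\Delta$ all occur in $D$, and hence
\begin{equation}\label{eq:sigma}
\sigma(h)\le\tfrac12\kappa(h)+\tfrac1d\rho(h).
\end{equation}

For $\Psi\in C_c^\infty(N)$ and $z\in MA$, let $\Psi^z$ be the density of the image of the measure $\Psi(n)\dd n$ under the map $n\mapsto znz^{-1}$. We write $\|\Psi\|_{\op}$ for the norm of convolution by $\Psi$ on $L^2(N)$, and regard $D$ as a distribution supported at the identity.

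\begin{lemma}\label{lem:test}
Fix $\chi,\psi\in C^\infty_c(N)$. If $H\in\fa^+$, $h\in WH$ and $a=\exp h$, then
\[
\|\chi*D*\psi^a\|_{\op}\lesssim\exp\Bigl(-\bigl(1-\tfrac d2\bigr)\sigma(h)-\tfrac12\rho(H)-\tfrac12\rho(h)\Bigr).
\]
\end{lemma}

We postpone the proof of the lemma.

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
By continuity, we may suppose that $\alpha(H)>0$ for each simple root $\alpha$ that is not orthogonal to $\xi$. The case where $H=0$ is trivial. Put $h\coloneqq wH$ and $a_t\coloneqq\exp(th)$, and write $\pi$ and $\tilde\pi$ for $\pi_\lambda$ and $\pi_{-\lambda}$.

Let $Q=LU$ be the parabolic subgroup in which $L$ is the centraliser of $h$ and $U$ corresponds to the roots that are positive on $h$. Let $\bar Q=L\bar U$ be its opposite. By induction in stages and conjugation by $w$, we may realise $\pi$ as $\Ind_Q^G\pi'$. Here $\pi'$ is a unitary spherical principal series representation of $L$, twisted by a real character that is strictly dominant for $U$.

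Langlands' lemma \cite[Section VII.11]{Kn}, \cite[Section 5.3]{Wa} now applies. The integral $Jv(x)\coloneqq\int_{\bar U}v(\bar ux)\dd\bar u$ defines a nonzero continuous intertwining operator from the smooth vectors of $\pi$ to those of $\Ind_{\bar Q}^G\pi'$. With a suitable normalisation of measures,
\begin{equation}\label{eq:limit}
\lim_{t\to+\infty}e^{t(\rho-\lambda)(H)}\langle\pi(a_t)v,\tilde v\rangle=\langle Jv(1),\tilde v(1)\rangle
\end{equation}
for all $K$-finite $v$ and $\tilde v$. Applied to $\phi_\xi$, this shows that $e^{t(\rho-\xi)(H)}\phi_\xi(a_t)$ is bounded for $t\ge0$. By the first inequality of \eqref{eq:coef} and density, \eqref{eq:limit} therefore holds for all smooth vectors. The target of $J$ has the same character as $\pi$, so it is irreducible and $J$ has dense range.

For each monomial of $D$,
\[
\langle\pi(X^-X^0X^+)\pi(a_t)v,\tilde v\rangle
=e^{-t\epsilon(X^+)}\langle\pi(a_t)\pi(X^0X^+)v,\tilde\pi(\check X^-)\tilde v\rangle,
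\]
where $\check X^-$ is the image of $X^-$ under the principal anti-automorphism. It follows from \eqref{eq:limit} that
\begin{equation}\label{eq:B}
\lim_{t\to+\infty}e^{t\sigma(h)+t(\rho-\lambda)(H)}\langle\pi(D)\pi(a_t)v,\tilde v\rangle=B(v,\tilde v),
\end{equation}
where
\[
B(v,\tilde v)\coloneqq\sum\bigl\langle\pi'(Z_{X^-,X^+})\,(Jv)(1;X^+),\ \tilde v(1;\check X^-)\bigr\rangle .
\]
The sum is over the pairs $(X^-,X^+)$ that occur in $D$ and satisfy $\epsilon(X^+)=\sigma(h)$. The element $Z_{X^-,X^+}$ is the nonzero linear combination of monomials $X^0$ that accompanies the pair.

We claim that the continuous bilinear form $B$ is not zero. A smooth vector of $\Ind_{\bar Q}^G\pi'$ may be prescribed freely on a neighbourhood of $1$ in $U$, and $\tilde v$ may be prescribed freely on a neighbourhood of $1$ in $\bar U$. So the derivatives that appear in $B$ may be chosen so that only one term of the sum survives, with arbitrary smooth vectors as its entries. Next, $Z_{X^-,X^+}$ lies in the enveloping algebra of $L\cap N$, which is a maximal unipotent subgroup of $L$. This algebra acts faithfully in $\pi'$, because $\pi'$ contains $C_c^\infty(L\cap N)$ as the space of functions supported in an open Bruhat cell. Since $J$ has dense range, the claim follows.

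Choose $K$-finite vectors $v$ and $\tilde v$ such that $B(v,\tilde v)\ne0$. Then choose $\chi,\psi\in C_c^\infty(N)$ so close to the Dirac measure that $B(\pi(\psi)v,\tilde\pi(\check\chi)\tilde v)\ne0$. By irreducibility, $v$ and $\tilde v$ are obtained from the $K$-fixed vectors by applying elements of $C_c(G)$. Hence $f\coloneqq\langle\pi(\cdot)v,\tilde v\rangle$ is an absolutely convergent integral of two-sided translates of $\phi_\lambda$, and so is a multiplier.

The function $n\mapsto f(na_t)$ is a multiplier of $N$, of norm at most $\|f\|_{\cb}$. As $N$ is amenable, this function lies in the dual of the reduced $C^*$-algebra of $N$, with the same bound on its norm \cite{DCH}. Testing it against $\chi*D*\psi^{a_t}$ gives
\[
\bigl|\langle\pi(D)\pi(a_t)\pi(\psi)v,\tilde\pi(\check\chi)\tilde v\rangle\bigr|
\le\|f\|_{\cb}\,\|\chi*D*\psi^{a_t}\|_{\op}.
\]
Let $t\to+\infty$, and compare \eqref{eq:B} with Lemma \ref{lem:test}. Since $\sigma(th)=t\sigma(h)$, we obtain
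\[
(\xi-\rho)(H)-\sigma(h)\le-\bigl(1-\tfrac d2\bigr)\sigma(h)-\tfrac12\rho(H)-\tfrac12\rho(h).
\]
That is, $\xi(H)\le\frac12\rho(H)+\frac d2\sigma(h)-\frac12\rho(h)$, and \eqref{eq:sigma} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:test}]
Put $\Phi\coloneqq\chi*\psi^a$. We first show that
\begin{equation}\label{eq:L2}
\|\Phi\|_2\lesssim e^{-(\rho(H)+\rho(h))/2}
\qquad\text{and}\qquad
\|D*\Phi\|_2\lesssim e^{-\sigma(h)-(\rho(H)+\rho(h))/2}.
\end{equation}
Let $\Omega$ be a symmetric compact subset of $N$ that contains the supports of $\chi$ and $\psi$. Clearly $\|\Phi\|_1\lesssim1$, while
\[
|\Phi(n)|\lesssim\bigl|\{x\in\Omega:nax^{-1}a^{-1}\in\Omega\}\bigr|.
\]
If $x_0$ and $x$ both lie in this set, then $x_0x^{-1}\in\Omega^2\cap a^{-1}\Omega^2a$. Computing in exponential coordinates, we see that
\[
\|\Phi\|_\infty\lesssim\prod_{\alpha>0}\min\bigl(1,e^{-d\alpha(h)}\bigr)=e^{-\rho(H)-\rho(h)}.
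\]
This gives the first inequality. Since $D$ is central, $D*\Phi=\chi*D*\psi^a$, and this is a linear combination of the functions
\[
e^{-\epsilon(X^+)}\,(\chi*X^-X^0)*(X^+*\psi)^a .
\]
The second inequality now follows from the first.

Put $\Psi\coloneqq D*\Phi$. By (a), $\|\Psi\|_{\op}\le\sup_t\|\tau_t(\Psi)\|_{\HS}$. The group $MA$ acts on the parameters $t$ through the independent characters $\beta_r$, so its orbit maps are submersions. Further, $\tau_t(\Psi^z)$ is unitarily equivalent to $\tau_{z\cdot t}(\Psi)$. Apply the Sobolev inequality to the Hilbert space valued function $z\mapsto\tau_t(\Psi^z)$ on a fixed neighbourhood of the identity in $MA$. This gives
\[
\sup_t\|\tau_t(\Psi)\|_{\HS}^2\lesssim\sum_{\Psi'}\int\|\tau_t(\Psi')\|_{\HS}^2\dd^\times t,
\]
where $\Psi'$ runs over the derivatives of $z\mapsto\Psi^z$ at the identity, up to a fixed order.

Now $D$ is an eigenvector for $MA$, and $MA$ commutes with $a$. So each $\Psi'$ is a finite sum of functions $D*\Phi'$, where $\Phi'=\chi'*(\psi')^a$ and $\chi',\psi'\in C_c^\infty(N)$ do not depend on $a$. Write $\mathrm{d}m$ for Plancherel measure. By (a), (b) and H\"older's inequality,
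\begin{align*}
\int\|\tau_t(D*\Phi')\|_{\HS}^2\dd^\times t
&\lesssim\int|\tau_t(D)|^{2-d}\,\|\tau_t(\Phi')\|_{\HS}^2\dd m(t)\\
&\le\|D*\Phi'\|_2^{2-d}\,\|\Phi'\|_2^{d}.
\end{align*}
The lemma follows from \eqref{eq:L2}, applied to $\Phi'$.
\end{proof}

\section{The spherical functions}

We first put Theorem \ref{thm:necessary} in a form that involves only the fundamental coweights $\omega_j$.

\begin{proposition}\label{prop:facets}
Let $G$, $\lambda$ and $\xi$ be as in Theorem \ref{thm:necessary}. Suppose that $\eta\in\fa^*$ is dominant and that
\[
\eta(\omega_j)\ge\tfrac12\rho(\omega_j)+\tfrac d4\min_{w\in W}\kappa(w\omega_j)\qquad\forall j.
\]
Then $\xi(\omega_j)\le\eta(\omega_j)$ for all $j$.\end{proposition}

\begin{proof}
Write $\xi-\eta=\sum_jy_j\alpha_j$, where the $\alpha_j$ are the simple roots, and let $y$ be the sum of the terms with $y_j>0$. Suppose that $y\ne0$. Distinct simple roots have nonpositive inner product, so $\langle\xi-\eta,y\rangle\ge|y|^2>0$. Hence there is an index $j$ such that $y_j>0$ and $\langle\xi-\eta,\alpha_j\rangle>0$. As $\eta$ is dominant, $\langle\xi,\alpha_j\rangle>0$. Theorem \ref{thm:necessary} then applies with $H=\omega_j$, and gives $y_j\le0$, which is a contradiction.
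\end{proof}

\subsection{The special linear groups}
By Kostant's theorem \cite{Ko69}, the representation $\pi_\lambda$ of $\SL(n,\F)$ is irreducible if no difference $\lambda_i-\lambda_j$ is a nonzero integer. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G\coloneqq\SL(n,\F)$, where $n\ge2$.
\begin{itemize}
\item[1.] If $\lambda$ satisfies all the inequalities \eqref{eq:main}, then $\phi_\lambda$ is a multiplier, and so is every matrix coefficient of $\pi_\lambda$ between smooth vectors.
\item[2.] If $\pi_\lambda$ is irreducible and $\phi_\lambda$ is a multiplier, then $\lambda$ satisfies all the inequalities \eqref{eq:main} with $\le$ in place of $<$.
\end{itemize}
In particular, \eqref{eq:main} defines the interior of the set $\{\lambda:\|\phi_\lambda\|_{\cb}<\infty\}$.
\end{theorem}

\begin{proof}
Let $\xi$ be the dominant rearrangement of $\Re\lambda$. By \eqref{eq:lambda0}, the inequalities \eqref{eq:main} say that $\xi\prec\lambda_0$. The first inequality of \eqref{eq:coef} holds for all $\lambda$, so the functions in the first part are symbols of exponent $\xi+\varepsilon\rho$ for every $\varepsilon>0$. They are multipliers by Theorem \ref{thm:SL}.

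For the second part, note that reordering $\lambda$ changes neither $\phi_\lambda$ nor the irreducibility of $\pi_\lambda$, so we may suppose that $\Re\lambda=\xi$. Up to an added constant, $\omega_j$ has $j$ entries equal to $1$ and $n-j$ entries equal to $0$. Suppose that $n$ is odd or $j$ is even. Then the entries may be rearranged to give $h$ such that $h_r=h_{n+1-r}$ for all $r$, and $\kappa(h)=0$ by \eqref{eq:cascade}. Suppose instead that $n=2k$ and $j$ is odd. Then we may arrange that $h_r=h_{n+1-r}$ when $r<k$, while $h_k-h_{k+1}=1$. Since $n_k=1$, we have $\kappa(h)\le1$. Thus Proposition \ref{prop:facets} applies with $\eta=\lambda_0$.

The last assertion follows because the reducible parameters are nowhere dense.
\end{proof}

\subsection{Optimality}
The exponent $\lambda_0$ in Theorem \ref{thm:SL} cannot be increased in any direction. Indeed, suppose that $\xi$ is dominant and $\xi(\omega_j)>\lambda_0(\omega_j)$ for some $j$. Take $\lambda$ with real part $(1-\varepsilon)\xi$ and generic imaginary part. For small positive $\varepsilon$, the function $\phi_\lambda$ is a symbol of exponent $\xi$ but is not a multiplier.

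The critical parameter has a simple meaning. Let $m\coloneqq\lfloor(n-1)/2\rfloor$. The entries of $\lambda_0$ are those of the vectors $\rho$ for $\SL(m,\F)$ and $\SL(n-m,\F)$, merged in decreasing order. So $\phi_{\lambda_0}$ is the spherical function of the unitary representation on $L^2$ of the Grassmannian of $m$-planes in $\F^n$. In particular, some points on the boundary of \eqref{eq:main} give multipliers. The constant function $\phi_\rho$ shows that irreducibility cannot be dropped from the second part of Theorem \ref{thm:main} when $n\ge3$.

\subsection{Other groups}
Recall that, for $p>2$ and dominant $\Re\lambda$, the function $\phi_\lambda$ lies in $L^p(G)$ if and only if $\Re\lambda\prec(1-2/p)\rho$; see \cite[Section VIII.8]{Kn}.

\begin{corollary}
On every noncompact connected semisimple Lie group with finite centre, a bounded spherical function that lies in $L^p$ for some $p<4$ is a multiplier. Let $G$ be as in Section 4, and of type $A_l$ with $l\ge2$, or $D_l$ with $l$ odd, or $E_6$. Then $4$ cannot be replaced by any larger number.
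\end{corollary}

\begin{proof}
A bounded function in $L^p$ also lies in $L^q$ for all $q>p$, so the first assertion follows from Theorem \ref{thm:general}. For the listed types, $w_0\ne-1$. Hence some nonzero $h$ is annihilated by all the $\beta_r$, and $\kappa(h)=0$ by \eqref{eq:cascade}. Take $\lambda$ with real part $(\frac12+\varepsilon)\rho$ and generic imaginary part. By Theorem \ref{thm:necessary}, $\phi_\lambda$ is not a multiplier, although it lies in $L^p$ for all $p>4/(1-2\varepsilon)$.
\end{proof}

For the symplectic groups, where $\rho=d(n,n-1,\dots,1)$, our two conditions do not coincide. However, the two critical vectors differ by at most $d/2$ in each coordinate, whatever the rank.

\begin{corollary}
Let $G\coloneqq\Sp(n,\F)$, and suppose that $\xi\coloneqq\Re\lambda$ is dominant. If $\xi\prec\frac12\rho$, then $\phi_\lambda$ is a multiplier. If $\pi_\lambda$ is irreducible and $\phi_\lambda$ is a multiplier, then
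\[
\xi_1+\dots+\xi_j\le\tfrac12(\rho_1+\dots+\rho_j)+\tfrac d2\lceil j/2\rceil\qquad\forall j\in\{1,\dots,n\}.
\]
\end{corollary}

\begin{proof}
Only the second assertion is new. Take $h\coloneqq(0,\dots,0,1,-1,1,-1,\dots)$, with $j$ nonzero entries; it is conjugate to a positive multiple of $\omega_j$. Each involution of $\{1,\dots,i\}$ gives a monomial of the $i$th leading principal minor. Choose the involution that swaps the consecutive pairs of entries $1,-1$ among the first $i$ entries of $h$. The monomial has cost $0$ or $2$, according as these $i$ entries include an even or an odd number of nonzero ones.

The terms of least cost in a product of polynomials form the product of the terms of least cost in the factors. Hence $\kappa(h)\le2\lceil j/2\rceil$. Now apply Proposition \ref{prop:facets} to the dominant vector $\eta\coloneqq\frac12\rho+\frac d2(1,0,1,0,\dots)$.
\end{proof}

\subsection{An application}
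We end with a consequence for the noncommutative $L^p$ spaces of the group von Neumann algebra.

\begin{corollary}
Let $G\coloneqq\SL(n,\F)$ and $1\le p\le\infty$. Suppose that $f$ is a symbol of exponent $\xi$, where
\[
|1-2/p|\,(\rho-\lambda_0)\prec\rho-\xi .
\]
Then $f$ is a completely bounded Fourier multiplier on $L^p$.
\end{corollary}

\begin{proof}
The completely bounded norm of a Fourier multiplier $f$ is $\|f\|_\infty$ when $p=2$, and is $\|f\|_{\cb}$ when $p$ is $1$ or $\infty$. By interpolation and Theorem \ref{thm:SL}, a bump at $H$ has completely bounded norm $\lesssim_\varepsilon\exp(|1-2/p|(\rho-\lambda_0)(H)+\varepsilon|H|)$ on $L^p$. Now sum over the partition of unity used in the proof of Theorem \ref{thm:general}.
\end{proof}

\begin{remark}
We have shown that this condition is optimal only when $p$ is $1$ or $\infty$. Interpolation from square integrable symbols gives the same statement with $\rho$ in place of $\rho-\lambda_0$, and so asks for at least twice the rate of decay.
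\end{remark}

\end{document}
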